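\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{mathptmx}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{chunk}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Att}{Att}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
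\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\baselineskip=15pt

\title{Linkage of ideals of height three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{linkage, licci ideal, twisted conormal module, local cohomology, Hilbert scheme of points}

\begin{abstract}
Let $I$ be a Cohen--Macaulay ideal of height three, generically a complete intersection, in a regular local ring $R$ containing $\QQ$. We prove that $I$ is licci if and only if $I\otimes_R\omega_{R/I}$ is Cohen--Macaulay. We also prove that, in characteristic zero, the smooth points of the Hilbert scheme of points of a smooth threefold are exactly the licci subschemes, and that every component other than the smoothable one is generically nonreduced.
\end{abstract}

\maketitle

\section{Introduction}

An ideal of a regular local ring $R$ is called \emph{licci} if a finite chain of links joins it to a complete intersection. By the theorem of Ap\'ery, Gaeta, Peskine and Szpiro \cite{PS}, an ideal of height two is licci if and only if it is Cohen--Macaulay. In height three, Gorenstein ideals are licci \cite{W}, but many Cohen--Macaulay ideals are not. One is therefore led to look for homological conditions that detect licci ideals. Huneke \cite{Hu} proved that their Koszul homology is Cohen--Macaulay. Buchweitz \cite{Bu} proved that their \emph{twisted conormal module} $I\otimes_R\omega_{R/I}$ is Cohen--Macaulay, a property that Herzog \cite{He} had studied in deformation theory. The local cohomology of this module is a standard tool for showing that an ideal is not licci; see \cite{BU,KMMNP}. In arbitrary height these necessary conditions are not sufficient \cite{Jo}. In height three, Guerrieri, Ni and Weyman \cite{GNW1,GNW2} have characterized licci ideals by the surjectivity of a map built from a representation of a Kac--Moody algebra, and have described their generic models.

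In related work of Sadeghi \cite{Sa}, depth conditions are read from local cohomology and carried across a link. In particular, \cite[Theorem 4.5]{Sa} converts the Cohen--Macaulayness of a module $M\otimes\omega$ into the vanishing of the modules $\Ext^i(M,R)$. We apply this conversion to the conormal module in Section 5. We show that in height three the condition of Buchweitz is sufficient (see Corollaries \ref{att} and \ref{ext} for other formulations).

\medskip
\noindent\textbf{Theorem A.}
{\it Let $R$ be a regular local ring containing $\QQ$, and let $I$ be a Cohen--Macaulay ideal of height three which is generically a complete intersection. Then $I$ is licci if and only if $I\otimes_R\omega_{R/I}$ is Cohen--Macaulay.}
\medskip

For ideals of finite colength the corresponding problem concerns the Hilbert scheme of points. This scheme is smooth for a smooth surface \cite{Fo} and singular in general for a threefold. Licci subschemes are smooth points of it. Jelisiejew, Ramkumar and Sammartano \cite{JRS} conjectured the converse for the smoothable component of $\Hilb^d(\mathbb{A}^3)$, and proved it for monomial ideals. We prove the converse at every point.

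\medskip
\noindent\textbf{Theorem B.}
{\it Let $Y$ be a smooth irreducible quasi-projective threefold over an algebraically closed field of characteristic zero, and let $Z\subset Y$ be a subscheme of finite length $d$. Then $\Hilb^d(Y)$ is smooth at $[Z]$ if and only if the ideal of $Z$ is licci at every point of $Z$. Moreover, every irreducible component of $\Hilb^d(Y)$ other than the smoothable one is generically nonreduced.}
\medskip

It follows that $\Hilb^d(\mathbb{A}^3)$ is nonreduced for $d\geq78$ (Corollary \ref{78}). The question whether Hilbert schemes of points are reduced goes back to Fogarty \cite{Fo}. Jelisiejew \cite{J1,J2} gave a negative answer in dimension at least four, and we know of no earlier answer in dimension three. Theorem B fails in dimension four, where there are generically smooth components that are not smoothable \cite{IE}. We do not address the further prediction of \cite{JRS} that smooth points carry broken Gorenstein structures.

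Both theorems are reduced, following Herzog \cite{He}, to a statement about rigid ideals. The main new observation is that a rigid ideal of height three with Cohen--Macaulay twisted conormal module is stable under a torus whose rank is the second Betti number of the quotient. This comes from the self-duality that underlies the symmetric obstruction theory of ideal sheaves on threefolds \cite{BF}. We then follow each coordinate axis through generic links in the sense of Huneke and Ulrich \cite{HU}, and compare the weights by means of a quadratic form. The form and the grading that we use were suggested by the root lattices and gradings of \cite{GNW1,GNW2}, although no result of those papers is needed.

Section 2 contains the background on linkage and on torus actions. The torus is constructed in Section 3. In Section 4 we study its weights under linkage and prove the statement about rigid ideals. Theorems A and B are deduced in Section 5.

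\section{Definitions and preliminary results}

In what follows, $R$ is a regular local ring containing $\QQ$, the field $k$ is algebraically closed of characteristic zero, and $S=k[[x_1,\dots,x_n]]$. The maximal ideal is denoted by $\fm$, and $\Der S$ is the free $S$--module on the $\partial/\partial x_i$. The letter $I$ stands for a proper Cohen--Macaulay ideal of height three in $R$ or in $S$. We set
$$M_I=I\otimes_R\omega_{R/I},\qquad N_I=\Hom_R(I,R/I).$$

\begin{chunk}\label{link}\textbf{Linkage.} (\cite{PS,HU})
A \emph{link} of $I$ is an ideal $J=(g):I$, where $g=(g_1,g_2,g_3)$ is a regular sequence in $I$. One has $J/(g)\cong\omega_{R/I}$. We allow $I=(g)$, in which case $J=R$. Otherwise $J$ is Cohen--Macaulay of height three and $I=(g):J$. Thus $I$ is licci exactly when a chain of links leads from $I$ to the unit ideal.

Let $F$ be a free resolution of $R/I$ of length three with $F_0=R$, not necessarily minimal, and let $K$ be the Koszul complex on $g$. The dual of the mapping cone of a comparison map $K\to F$ resolves $R/J$. If $K_1$ maps isomorphically onto a direct summand of $F_1$, this resolution reduces to
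\begin{equation}\label{cone}
0\longrightarrow(F_1/K_1)^*\longrightarrow F_2^*\longrightarrow K_2^*\oplus F_3^*\longrightarrow K_3^*.
\end{equation}
We use the following standard facts.
\begin{enumerate}[\rm(i)]
\item Let $R\to R'$ be a homomorphism of regular local rings, not necessarily local, such that $IR'$ is proper of height at least three. Then $F\otimes_RR'$ resolves $R'/IR'$, by the acyclicity lemma. If $g$ remains a regular sequence in $R'$, then $JR'=(g)R':IR'$, because the mapping cone commutes with base change.
\item Let $I,J\subset S$ be proper ideals linked by $g$, and let $O$ be an Artinian local $k$--algebra with residue field $k$. If $J_O\subset S\otimes_kO$ is a flat deformation of $J$ and $g_O$ is a lifting of $g$ to $J_O$, then $I_O=(g_O):J_O$ is a flat deformation of $I$, and $J_O=(g_O):I_O$. This also follows from the mapping cone.
\item The ideal $I$ is licci if $R/I$ is Gorenstein \cite{W}. It is also licci if it contains an element $x\notin\fm^2$, since $I/(x)$ then has height two in the regular ring $R/(x)$.
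\end{enumerate}
\end{chunk}

The next result is due to Buchweitz and Ulrich \cite{Bu,BU}. We include a proof, since we need it with no hypothesis at the minimal primes.

\begin{prop}\label{inv}
If $J$ is a proper link of $I$, then $\hh^i_\fm(M_I)\cong\hh^i_\fm(M_J)$ for $i<\dim R/I$. In particular, $M_I$ is Cohen--Macaulay if and only if $M_J$ is, and $M_I$ is Cohen--Macaulay when $I$ is licci.
\end{prop}

\begin{proof}
Let $\fc=(g)$ define the link, so that $M_I=I\otimes(J/\fc)$. Since $\fc/\fc^2$ is free over $R/\fc$, the map $\fc\otimes(J/\fc)\to\fc/\fc^2$ is injective with cokernel $(R/J)^3$. Its pushout along $\fc\otimes(J/\fc)\to M_I$ gives an exact sequence
$$0\longrightarrow M_I\longrightarrow\Pi_I\longrightarrow(R/J)^3\longrightarrow0.$$
Hence $\hh^i_\fm(M_I)\cong\hh^i_\fm(\Pi_I)$ for $i<\dim R/I$.

The module $\Pi_I$ is the quotient of $(I\otimes J)\oplus\fc/\fc^2$ by the elements $(a\otimes c,0)$ and $(c\otimes b,-\overline{cb})$, where $a\in I$, $b\in J$ and $c\in\fc$. Likewise $\Pi_J$ is the quotient by the elements $(c\otimes b,0)$ and $(a\otimes c,-\overline{ac})$. The involution $(a\otimes b,z)\mapsto(-a\otimes b,z+\overline{ab})$ exchanges the two submodules. Therefore $\Pi_I\cong\Pi_J$. The last assertion follows because $M_I\cong(R/I)^3$ for a complete intersection.
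\end{proof}

\begin{chunk}\label{tor}\textbf{Torus actions.}
Let a torus $T$ act on $S$ so that each $x_i$ is a weight vector, of weight $v_i$. Let $\Lambda$ be the character group of $T$ tensored with $\QQ$. A complex of finite free $S$--modules is \emph{homogeneous} if its terms have bases of weight vectors and its differentials preserve weights. A module is homogeneous if it has a homogeneous presentation. Stable submodules of such a module are generated by weight vectors, so it has a homogeneous minimal free resolution.

For a homogeneous module $M$, let $[M]\in\ZZ[\Lambda]$ be the alternating sum of the symbols $e^w$, where $w$ runs over the weights of the basis elements in a finite homogeneous free resolution. This class is additive on exact sequences. Let $\fJ$ be the augmentation ideal of $\ZZ[\Lambda]$. We extend any function $\varphi\colon\Lambda\to\QQ$ linearly to $\ZZ[\Lambda]$ by $e^w\mapsto\varphi(w)$. A polynomial function of degree less than $c$ then vanishes on $\fJ^c$.
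\begin{enumerate}[\rm(i)]
\item If $\dim M\leq n-c$, then $[M]\in\fJ^c$ (cf.\ \cite[Chapter 8]{MS}). Indeed, the class and the dimension do not change on passing to the associated graded module and then to a monomial degeneration. The latter is filtered by modules whose classes are $e^w\prod(1-e^{v_i})$, with at least $c$ factors in the product.
\item If $I$ is homogeneous and radical, then $[N_I]-3[S/I]\in\fJ^4$. To see this, filter both modules by twists of the rings $S/\fp$, with $\fp$ a homogeneous prime. Each minimal prime of $I$ occurs three times in $N_I$ and once in $S/I$. By (i), the twists and the remaining primes contribute only elements of $\fJ^4$.
\item Let $t$ be one of the variables, of weight $v\neq0$, and let $\fp_t$ be the ideal generated by the others, so that $S/\fp_t=k[[t]]$. Let $G$ be a bounded homogeneous free complex that is exact after localization at $\fp_t$. The entries of $G\otimes_Sk[[t]]$ are monomials in $t$. Homogeneous row and column operations therefore decompose it into complexes $k[[t]]\xrightarrow{\,t^j\,}k[[t]]$. In each summand the weight of the source is that of the target plus $jv$.
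\end{enumerate}
\end{chunk}

\section{Rigid ideals and torus actions}

Every derivation of $S$ induces an element of $N_I$. The ideal $I\subset S$ is \emph{rigid} if the resulting map $\Der S\to N_I$ is surjective.

\begin{dfn}\label{model}
A \emph{model} is a rigid ideal $I\subset S$ such that $M_I$ is Cohen--Macaulay. We set
$$D_I=\{\delta\in\fm\Der S\mid\delta(I)\subseteq I\}.$$
A model is \emph{minimal} if every derivation preserving $I$ belongs to $D_I$. In that case the $\partial/\partial x_i$ generate $N_I$ minimally.
\end{dfn}

If a model is generated by three elements, rigidity shows that their Jacobian matrix has rank three at the origin. They are then part of a regular system of parameters.

\begin{lem}\label{near}
Let $I$ be a model in $n$ variables.
\begin{enumerate}[\rm(i)]
\item If $I$ is not minimal, then after a change of coordinates it is extended from a model in $n-1$ variables.
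\item Suppose that $I$ is homogeneous, and let $\fp$ be a prime ideal that fails to contain some variable of nonzero weight. Let $k'$ be an algebraic closure of the fraction field of $S/\fp$, and consider the Taylor expansion
$$\tau\colon S\longrightarrow S'=k'[[z_1,\dots,z_n]],\qquad f\longmapsto\sum_\mu\overline{\partial^\mu f}\,z^\mu/\mu!.$$
Then $S'$ is faithfully flat over $S_\fp$. The ideal $IS'$ is either the unit ideal or a model that is not minimal.
\end{enumerate}
\end{lem}

\begin{proof}
(i). A derivation outside $\fm\Der S$ equals $\partial/\partial x_n$ in suitable coordinates. If it preserves $I$, then $I$ is extended from $k[[x_1,\dots,x_{n-1}]]$. The conditions defining a model descend by faithful flatness.

(ii). The map $\tau$ is the composite of $S\to(S/\fp)[[z]]$, $x_i\mapsto\overline{x}_i+z_i$, with the flat map $(S/\fp)[[z]]\to k'[[z]]$. The first map is flat because the $\overline{x}_i+z_i$ form a regular sequence. The maximal ideal of $S'$ contracts to $\fp$.

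Suppose that $IS'$ is proper. Flat base change commutes with the formation of $M_I$ and $N_I$, and it preserves the perfection of $M_I$. As $\tau$ commutes with partial derivatives, $IS'$ is a model. Choose a linear form $\xi$ on $\Lambda$ that is nonzero on the weight of a variable outside $\fp$. Then $\sum\xi(v_i)\tau(x_i)\,\partial/\partial z_i$ preserves $IS'$, and one of its coefficients is a unit.
\end{proof}

The rest of the paper depends on the following theorem.

\begin{thm}\label{torus}
Let $I$ be a model, and let $(F,d)$ be the minimal free resolution of $S/I$.
\begin{enumerate}[\rm(i)]
\item The image of $D_I$ in $\mathfrak{gl}(I/\fm I)$ contains a Borel subalgebra.
\item In suitable coordinates, $F$ is homogeneous for a torus $T$ such that the weights of $F_2$ form a basis of $\Lambda$.
\item Suppose that $I$ is minimal. Let $a_i$, $b_j$, $c_l$ be the weights of $F_1$, $F_2$, $F_3$. Then
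\begin{equation}\label{class}
[N_I]=\sum_{i=1}^n(e^{-v_i}-e^{v_i})+\sum_{i,j}e^{b_j-a_i}+\sum_{j,l}e^{c_l-b_j}-\sum_{i,l}e^{c_l-a_i}-L,
\end{equation}
where $L$ is a sum of terms of the forms $e^{a_i-a_{i'}}$, $e^{b_j-b_{j'}}$ and $e^{c_l-c_{l'}}$.
\end{enumerate}
\end{thm}

\begin{proof}
A bar denotes reduction modulo $\fm$.

\emph{Step 1: the automorphism group.}
Let $\mathcal{G}$ be the group of pairs $(\phi,\Phi)$, where $\phi$ is a $k$--automorphism of $S$ and $\Phi$ is a $\phi$--semilinear automorphism of the complex $F$ with $\Phi_0=\phi$. It is the inverse limit of the analogous linear algebraic groups attached to $(S/\fm^j,F/\fm^jF)$, $j\geq2$. Replace each of these groups by the stable image of the later ones. The transition maps are then surjective with unipotent kernels. In characteristic zero they are also surjective on Lie algebras.

It follows that the image $H$ of $\mathcal{G}$ in $\prod_{i=1}^3\GL(\overline{F}_i)$ is an algebraic group. Its Lie algebra $\fh$ consists of the reductions of the operators $\Delta$ on $F$ such that $\Delta$ commutes with $d$, the component $\Delta_0=\delta$ lies in $D_I$, and $\Delta(fu)=\delta(f)u+f\Delta(u)$ for $f\in S$ and $u\in F$. Moreover, every torus of $H$ is the image of a torus of $\mathcal{G}$. By linear reductivity, $F$ is homogeneous for the latter torus in suitable coordinates and bases.

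Let $\str$ denote the alternating trace on $F_1\oplus F_2\oplus F_3$, so that $\str(1)=\rank I=1$. For any torus as above, \ref{tor}(i) gives $\sum a_i-\sum b_j+\sum c_l=0$. The alternating determinant is thus trivial on a maximal torus of $H$, hence on the identity component. Therefore $\str$ vanishes on $\fh$.

\emph{Step 2: a self-dual complex.}
The cohomology of the complex $\Hom_S(F_{\geq1},F_{\geq1})$ consists of
$$\Hom_S(I,I)=S,\qquad\Ext^1_S(I,I)\cong N_I,\qquad\Ext^2_S(I,I)\cong M_I.$$
The first two identifications hold because $I$ has grade three, and the third because $I$ has projective dimension two. This complex is the direct sum of $S\cdot1$ and $E=\ker(\str)$. The complex $E$ lies in degrees $-2,\dots,2$, and its only cohomology is $N_I$ in degree one and $M_I$ in degree two. The pairing $\str(\alpha\beta)$ identifies $E$ with $E^*$.

Let $G$ be the minimal free resolution of $N_I$, placed in degrees at most one. Let $\iota\colon G\to E$ induce the identity on $\hh^1$, and let $C$ be its cone. The only cohomology of $C$ is $M_I$, in degree two. Consider the dual triangle $C^*\to E\to G^*$. Since $M_I$ is perfect of grade three, $C^*$ has cohomology only in degree one. Since $N_I$ has grade at least three, $\hh^i(G^*)=0$ for $i\leq1$. Hence $C^*\to E$, like $\iota$, is the truncation of $E$ in degrees at most one. It follows that $N_I\cong\Ext^3_S(M_I,S)$ is perfect, so that $G$ lies in degrees $-2,\dots,1$, and that there is an exact triangle
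$$G\xrightarrow{\ \iota\ }E\xrightarrow{\ \iota^*\ }G^*\longrightarrow G[1].$$

All differentials vanish modulo $\fm$. Let $\fl$ be the image of $\overline{G}^0\to\overline{E}^0$. By exactness, $\fl$ is also the kernel of the transposed map, that is,
\begin{equation}\label{lag}
\fl=\fl^\perp\quad\text{in }\overline{E}^0.
\end{equation}
We also obtain $\overline{G}^{-2}\cong\overline{E}^{-2}$ and an exact sequence
\begin{equation}\label{seq}
0\to\overline{G}^{-1}\to\overline{E}^{-1}\to(\overline{G}^1)^*\to\overline{G}^0\to\fl\to0.
\end{equation}

\emph{Step 3: the inclusion $\fl\subseteq\fh$.}
Fix bases of the $F_i$, and let derivations act on vectors and matrices entrywise. For $\delta\in\Der S$, the matrices $\delta(d_2)$, $\delta(d_3)$ form a cocycle $\delta(d)\in E^1$. Since $d_1\delta(d_2)=-\delta(d_1)d_2$, its class is, up to sign, the image of $\delta$ in $N_I$. By rigidity we may choose $\iota$ so that it sends a basis of $G^1$ to cocycles of this form.

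Let $A\in\iota(G^0)$. As $G$ is minimal, $dA-Ad=\delta(d)$ for some $\delta\in\fm\Der S$. The operator $\delta+A$ commutes with the differential of $F_{\geq1}$, so it induces an operator on $I$. The latter differs from $\delta|_I$ by an element $f\in\Hom_S(I,S)=S$. Thus $\delta\in D_I$, and $\Delta=\delta+A-f$ extends to $F$ with $\Delta_0=\delta$. Hence $\overline{A}-\overline{f}\in\fh$. Applying $\str$ gives $\overline{f}=0$, so $\overline{A}\in\fh$.

\emph{Step 4: conclusion.}
Let $\fh_i$ be the projection of $\fh$ to $\mathfrak{gl}(\overline{F}_i)$, and let $\fh_i^\perp$ be its orthogonal for the trace form. We claim that $\fh_i^\perp\subseteq\fh_i+k\cdot1$. Indeed, regard $X\in\fh_i^\perp$ as an endomorphism of $\overline{F}_{\geq1}$ with its other components zero, and put $\chi=\str X$. Then $X-\chi\cdot1$ lies in $\overline{E}^0$ and is orthogonal to $\fh$. By Step 3 and \eqref{lag} it belongs to $\fl\subseteq\fh$, which proves the claim.

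We next check that $X$ is nilpotent. Its eigenvalues $\xi_1,\xi_2,\dots$ satisfy $\chi=\pm\sum\xi_j$, with the plus sign for $i$ odd. Since $\fh$ is algebraic, for every $\QQ$--linear map $\pi\colon k\to\QQ$ it contains the element obtained by applying $\pi$ to the eigenvalues of the semisimple part of $X-\chi\cdot1$. Pairing this element with $X$ and applying $\pi$ gives
\begin{equation}\label{eig}
\sum_j\pi(\xi_j)^2=\pm\Big(\sum_j\pi(\xi_j)\Big)^2.
\end{equation}
For $i=2$ the sign is negative, so all $\pi(\xi_j)$ vanish and $X$ is nilpotent. In particular $\chi=0$ and $X\in\fh_2$. Thus $\fh_2^\perp$ is an ideal of $\fh_2$ consisting of nilpotent elements. By Engel's theorem it is strictly triangular in some basis, and hence $\fh_2$ contains a Borel subalgebra. The image of $H$ in $\GL(\overline{F}_2)$ therefore contains a maximal torus. A torus of $\mathcal{G}$ mapping isogenously onto it satisfies (ii).

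For $i=1$, the same argument applied to the traceless elements of $\fh_1^\perp$ shows that $\fh_1+k\cdot1$ contains a Borel subalgebra. It remains to see that $1\in\fh_1$. Take the torus of (ii). By \ref{tor}(i), $\sum a_i^2+\sum c_l^2=\sum b_j^2$ in the symmetric algebra of $\Lambda$, so the $a_i$ and $c_l$ span $\Lambda$. They number $\dim\Lambda+1$, and so satisfy exactly one linear relation up to scale. Let $\deg$ be the linear form with $\deg b_j=1$ for all $j$. Contracting the quadratic identity with $\deg$ and subtracting the linear identity, we find that this relation is
$$\sum_i(\deg a_i-1)a_i+\sum_l(\deg c_l-1)c_l=0;$$
it is nontrivial because its coefficients add up to $-1$. If $\deg c_l\neq1$ for some $l$, the $a_i$ are therefore linearly independent, and $1\in\fh_1$.

Suppose that $\deg c_l=1$ for all $l$, and put $X=\operatorname{diag}(1-\deg a_i)$ on $\overline{F}_1$. This case can be excluded only later, so we record what has been proved in all cases:
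\begin{equation}\label{nil}
\fh_1\text{ contains the nilradical of a Borel subalgebra of }\mathfrak{gl}(I/\fm I).
\end{equation}
Indeed, that nilradical is the derived algebra of a Borel subalgebra of $\fh_1+k\cdot1$. Only \eqref{nil} is used below in place of (i). The proof of (i) is completed in \ref{finish}, where we show that the exceptional case does not occur.

Finally, Step 2 can be carried out with homogeneous complexes and maps. If $I$ is minimal, the weights of $\overline{G}^1$ are $-v_1,\dots,-v_n$. Then \eqref{class} follows from \eqref{seq} and $\overline{G}^{-2}\cong\overline{E}^{-2}$, with $L$ the character of $\fl$.
\end{proof}

Every column of $d_1$ and $d_2$ is nonzero, so each $b_j$ is a sum of weights of variables. Hence the weights $v_1,\dots,v_n$ span $\Lambda$.

\begin{cor}\label{rad}
Every model is a radical ideal.
\end{cor}

\begin{proof}
Take a counterexample $I$ with $n$ least, over all fields $k$, and choose a torus as in Theorem \ref{torus}(ii). There is a minimal prime $\fp$ of $I$ such that $(S/I)_\fp$ is not reduced. If some variable of nonzero weight lies outside $\fp$, Lemma \ref{near} embeds $(S/I)_\fp$ into the reduced ring $S'/IS'$, which is impossible. Hence $\fp$ contains all such variables, and there are at most three of them. Then $\rank F_2=\dim\Lambda\leq3$, so $I$ has three generators. They are part of a regular system of parameters, a contradiction.
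\end{proof}

\section{Linkage and the weights of a resolution}

For $I\subset S$, let $\nu(I)$ be the least length of a chain of links from $Ik'[[x,y]]$ to the unit ideal, where $k'$ ranges over the algebraically closed extensions of $k$ and $y$ over finite sets of new variables. We put $\nu(I)=\infty$ if there is no such chain, and $\nu(S)=0$. The number $\nu(I)$ does not change under extensions of this kind. Our goal is to prove that it is finite for every model.

A triple $g$ of elements of $I$ is called \emph{general} if the $S$--linear map
$$D_I\longrightarrow(I/(g))^3,\qquad\delta\longmapsto(\delta g_1,\delta g_2,\delta g_3),$$
is surjective.

\begin{lem}\label{gen}
Let $I$ be a model.
\begin{enumerate}[\rm(i)]
\item There is a subspace $W\subseteq I/\fm I$ of codimension three such that every triple that is linearly independent modulo $W$ is general. In particular, every generating set of $I$ contains a general triple.
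\item A general triple $g$ is a regular sequence, and $J=(g):I$ is a model or the unit ideal. If $\nu(I)<\infty$, then $\nu(J)<\nu(I)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Let $W$ be the member of codimension three in the flag given by \eqref{nil}. The image of $D_I$ contains every endomorphism of $I/\fm I$ that kills $W$ and has image in $W$. Now apply Nakayama's lemma.

(ii). Choose a regular sequence $g'$ of length three in $I$. If $\nu(I)$ is finite, we may extend $S$ and assume that $g'$ starts a chain of $\nu(I)$ links in $S$ ending at the unit ideal. The triple $g$ stays general under this extension.

Let $\zeta$ be a new variable. Suppose that a triple $h$ in $IS[[\zeta]]$ satisfies $h\equiv g+\zeta^ju$ modulo $\zeta^{j+1}$, where $j\geq1$ and $u$ is a triple in $I$. Write $u=\delta g+Pg$, with $\delta\in D_I$ and $P$ a $3\times3$ matrix over $S$. Then
$$(1-\zeta^jP)\exp(-\zeta^j\delta)h\equiv g\pmod{\zeta^{j+1}}.$$
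Starting from $h=g+\zeta g'$ and passing to the limit, we obtain a $k[[\zeta]]$--automorphism of $S[[\zeta]]$ that preserves $I$ and $(x_1,\dots,x_n)$ and carries the ideal $(g+\zeta g')$ to $(g)$. It extends to an automorphism of $k'[[x]]$, where $k'$ is an algebraic closure of $k((\zeta))$.

Put $\eta=\zeta^{-1}$ and $B=S[\eta]_{(\fm,\eta)}$. The triple $g'+\eta g$ lifts $g'$, so it is a regular sequence in $B$. Since $B\to k'[[x]]$ is flat, $g+\zeta g'$ is a regular sequence in $k'[[x]]$, and hence so is $g$. If $\nu(I)$ is finite, we lift the remaining regular sequences of the chain to $B$, one after another. By \ref{link}(i), the ideal $(g'+\eta g):IB$ reaches the unit ideal in $\nu(I)-1$ links. Extending to $k'[[x]]$ and applying the automorphism gives $\nu(J)\leq\nu(I)-1$.

We return to the original ring $S$ and suppose that $J$ is proper. By Proposition \ref{inv}, $M_J$ is Cohen--Macaulay. Let $J_\epsilon$ be a deformation of $J$ over $k[\epsilon]/(\epsilon^2)$. Lift $g$ to $g_\epsilon$ in $J_\epsilon$, and put $I_\epsilon=(g_\epsilon):J_\epsilon$. As $I$ is rigid, an automorphism $1+\epsilon\delta$ makes $I_\epsilon$ constant. As $g$ is general, a second one, with $\delta\in D_I$, makes the ideal $(g_\epsilon)$ constant as well. Then $J_\epsilon$ is constant by \ref{link}(ii). Hence $J$ is rigid.
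\end{proof}

\begin{chunk}\label{num}\textbf{A quadratic form.}
Let $F$ be a homogeneous free resolution of $S/I$ of length three with $F_0=S$, not necessarily minimal. Denote the weights of $F_1$, $F_2$, $F_3$ by
$$a_1,\dots,a_f,\qquad b_1,\dots,b_{f+r-1},\qquad c_1,\dots,c_r.$$
We call $F$ \emph{full} if the $b_j$ form a basis of $\Lambda$, and we assume this from now on. By \ref{tor}(i), the following hold in the symmetric algebra of $\Lambda$:
\begin{equation}\label{hk}
\sum a_i+\sum c_l=\sum b_j,\qquad\sum a_i^2+\sum c_l^2=\sum b_j^2.
\end{equation}
Let $(\ ,\ )$ be the scalar product for which the $b_j$ are orthonormal, and let $\deg$ be the linear form with $\deg b_j=1$ for all $j$. Set
$$p_i=1-\deg a_i,\qquad q_l=\deg c_l-1,\qquad s=\sum q_l,\qquad\theta=1-s.$$

Let $P$ be the matrix whose rows are the coordinates of the $a_i$ and the $c_l$. It has one more row than it has columns. By \eqref{hk}, $P^{t}P$ is the identity and $P^t\mathbf{1}=\mathbf{1}$, where $\mathbf{1}$ denotes a column of ones. The vector $u=\mathbf{1}-P\mathbf{1}=(p_i;-q_l)$ therefore satisfies $P^tu=0$ and $u^tu=u^t\mathbf{1}=1$. Hence $PP^t+uu^t$ is the identity. Explicitly,
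\begin{equation}\label{gram}
\begin{gathered}
\sum p_i=1+s,\qquad\sum p_i^2+\sum q_l^2=1,\\
(a_i,a_{i'})=\delta_{ii'}-p_ip_{i'},\qquad(c_l,c_{l'})=\delta_{ll'}-q_lq_{l'},\qquad(a_i,c_l)=p_iq_l.
\end{gathered}
\end{equation}

Put $\gamma=\sum c_l$ and $\rho(w)=(w,\gamma)+s\deg w$. By \eqref{gram}, $\rho$ is the unique linear form with $\rho(a_i)=s$ and $\rho(c_l)=1+s$ for all $i$ and $l$. Define
$$Q(w)=(w,w)+(\deg w)^2,\qquad\Psi(w)=\theta\,Q(w)+2\rho(w)\deg w.$$
For a set $U$ of $r+1$ indices, put $\alpha_U=\sum_{j\in U}b_j-\gamma$. Since $(\gamma,\gamma)=r-s^2$ and $\theta^2+2s\theta=1-s^2$, we have
\begin{equation}\label{root}
\deg\alpha_U=\theta,\qquad\Psi(\alpha_U)=\theta\big(r+1-(\gamma,\gamma)+\theta^2+2s\theta\big)=2\theta.
\end{equation}
For example, for the Pfaffians of a generic alternating $5\times5$ matrix, $\theta=1/3$ and the ten $\alpha_U$ are the weights of the ten variables.
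\end{chunk}

We first show that these data are preserved by linkage.

\begin{lem}\label{move}
Let $F$ be a full resolution of $S/I$, and let $u_1,\dots,u_f$ be the entries of $d_1$. Adjoin variables $y_{ij}$ of weight $a_i-a_j$, for $i\leq3<j$, and put
$$g_i=u_i+\sum_{j>3}y_{ij}u_j\qquad(i=1,2,3).$$
Then $g$ is a regular sequence in $S[[y]]$. If the link $(g):IS[[y]]$ is proper, its resolution \eqref{cone} is full. This resolution has the same set of vectors $\alpha_U$ as $F$, and its triple $(\deg,\theta,\Psi)$ is a positive multiple of that of $F$.
\end{lem}

\begin{proof}
A prime containing $g$ either contains $I$, or fails to contain some $u_j$ with $j>3$. In the second case the Jacobian matrix of $g$ has rank three at that prime. In both cases its height is at least three, so $g$ is regular.

We mark the data of \eqref{cone} with a dash. With $\sigma=a_1+a_2+a_3$, its weights are
$$a':\ a_1,\ a_2,\ a_3,\ \sigma-c_l;\qquad b':\ \sigma-b_j;\qquad c':\ \sigma-a_i\quad(i>3).$$
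By \eqref{gram}, every $b'_j$ has degree $\mu=2-p_1-p_2-p_3\geq2-\sqrt3>0$. The differences of the $b_j'$ span $\ker(\deg)$. Hence the $b'_j$ form a basis, $\deg'=\deg/\mu$, and the two scalar products agree on $\ker(\deg)$. If $U'$ is the complement of $U$, then $\alpha'_{U'}=\alpha_U$ by \eqref{hk}. Thus $\theta'=\theta/\mu$ by \eqref{root}.

Suppose that $\theta\neq0$. The quadratic form $\Psi/\theta-\Psi'/\theta'$ vanishes on $\ker(\deg)$, so it is the product of $\deg$ and a linear form. By \eqref{root} that linear form vanishes on all the $\alpha_U$, and these span $\Lambda$. Hence $\Psi'=\Psi/\mu$.

Suppose that $\theta=0$. Then $s=s'=1$. The form $\rho$ takes the value $1$ on each $a_i$ and $2$ on each $c_l$, so it does the same on the $a'$ and the $c'$. Hence $\rho'=\rho$, and again $\Psi'=\Psi/\mu$.
\end{proof}

\begin{lem}\label{sum}
Let $I$ be a minimal model, with the torus of Theorem \ref{torus}{\rm(ii)}. Then its minimal resolution satisfies
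$$\sum_{i=1}^n\deg(v_i)\big(\Psi(v_i)-2\theta\big)=0.$$
\end{lem}

\begin{proof}
Consider the odd polynomial functions of degree at most three
$$\varphi_1=(Q-2)\deg,\qquad\varphi_2=\rho\deg^2,\qquad\varphi=\theta\varphi_1+2\varphi_2=(\Psi-2\theta)\deg.$$
Both $\varphi_1$ and $\varphi_2$ vanish on the term $L$ of \eqref{class}. Indeed, $\deg$ vanishes at $0$ and at $b_j-b_{j'}$, while $Q=2$ and $\rho=0$ at $a_i-a_{i'}$ and at $c_l-c_{l'}$ for distinct indices. By Corollary \ref{rad} and \ref{tor}(ii), $\varphi$ vanishes on $[N_I]-3[S/I]$. So \eqref{class} gives
$$2\sum\varphi(v_i)=\varphi(X_1-X_2-3[S/I]),$$
where $X_1=\sum e^{b_j-a_i}+\sum e^{c_l-b_j}$ and $X_2=\sum e^{c_l-a_i}$.

Put $A=\sum p_i^2$, $B=\sum q_l^2$ and $\kappa=s+B$, and recall that $A+B=1$. By \eqref{gram},
$$Q(b_j-a_i)=2-2(a_i,b_j),\qquad Q(c_l-b_j)=2-2(c_l,b_j),\qquad Q(c_l-a_i)=2.$$
Since $\sum_j(w,b_j)=\deg w$, we obtain
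$$\varphi_1(X_1)=-2\sum p_i(1-p_i)-2\sum q_l(1+q_l)=-4\kappa,\qquad\varphi_1(X_2)=0.$$
Also $Q=2\deg$ at each of $0$, $a_i$, $b_j$, $c_l$. Hence $\varphi_1([S/I])=0$ by \eqref{hk}.

Next, $\sum_j\rho(b_j)=fs+r(1+s)$ by \eqref{hk}. It follows that
\begin{align*}
\varphi_2(X_1)&=(r+s)A+(f-1-s)B,\\
\varphi_2(X_2)&=\sum_{i,l}(p_i+q_l)^2=rA+fB+2s(1+s),\\
\varphi_2([S/I])&=-s\sum(1-p_i)^2+fs+r(1+s)-(1+s)\sum(1+q_l)^2=-\kappa.
\end{align*}
Thus on $X_1-X_2-3[S/I]$ the function $\varphi_1$ has the value $-4\kappa$, and $\varphi_2$ has the value
$$sA-(1+s)B-2s(1+s)+3\kappa=2\theta\kappa.$$
The value of $\varphi$ is therefore zero.
\end{proof}

The next lemma evaluates a term of this sum when the corresponding coordinate axis is not contained in $V(I)$.

\begin{lem}\label{axis}
Let $F$ be a full resolution of $S/I$, and let $t$ be a variable of weight $v\neq0$ such that $I\not\subseteq\fp_t$. Let $(t^m)$ be the image of $I$ in $S/\fp_t$.
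\begin{enumerate}[\rm(i)]
\item There are a rational number $\kappa>0$ and an integer $\varepsilon$ such that
$$\deg v=m\kappa,\qquad\theta=\varepsilon\kappa,\qquad\Psi(v)=2\kappa.$$
\item After renumbering, $a_1=mv$, and each $a_i$ with $i>1$ is congruent modulo $\ZZ v$ to some $\alpha_U$. The degrees of these $a_i$, of all the $b_j$ and of all the $c_l$ lie in $\theta+\ZZ\deg v$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply \ref{tor}(iii) to $F$. After renumbering, $a_1=mv$, and the remaining $a_i$ together with the $c_l$ are the vectors $b_j-u_jv$, for certain integers $u_j$. Put $D=m^2+\sum u_j^2$. Substituting in \eqref{hk} and cancelling $v$ gives
$$m=\sum u_j,\qquad Dv=2\sum u_jb_j.$$
The first equation shows that $D$ is even. With $\kappa=2/D$, the second gives
$$\deg v=m\kappa,\qquad Q(v)=\kappa^2\Big(\sum u_j^2+m^2\Big)=2\kappa.$$

Let $U_0$ be the set of the $r$ indices $j$ that are paired with the $c_l$. Then $\gamma=\sum_{j\in U_0}b_j+zv$ for an integer $z$. Thus $s=zm\kappa$, and $\theta=\varepsilon\kappa$ with $\varepsilon=D/2-zm\in\ZZ$. Moreover $\rho(v)=\rho(a_1)/m=s/m$, so
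$$\Psi(v)=2\theta\kappa+2s\kappa=2\kappa.$$
This proves (i). For (ii), note that $\alpha_{U_0\cup\{j\}}=b_j-zv$ when $j\notin U_0$, and that $\deg b_j=1=\theta+z\deg v$ for all $j$.
\end{proof}

We can now prove the central result.

\begin{thm}\label{main}
Every model $I$ satisfies $\nu(I)<\infty$.
\end{thm}

\begin{proof}
Suppose that $\nu(I)=\infty$, with $n$ least over all fields $k$. By Lemma \ref{near}(i), $I$ is minimal. Choose a torus as in Theorem \ref{torus}(ii), so that the minimal resolution of $S/I$ is full. Call a variable of $S$ \emph{active} if its weight is nonzero. An active variable $t$ is \emph{inner} if $I\subseteq\fp_t$, and \emph{outer} otherwise.

\emph{Step 1: a chain of links for each active variable $t$.}
Let $\tau\colon S\to S'$ be the map of Lemma \ref{near}(ii) for the prime $\fp_t$. We construct ideals $I=I_0,I_1,\dots$ in rings $S_i=S[[y]]$, with full resolutions, such that $I_{i+1}$ is a link of $I_iS_{i+1}$. We regard $S'$ as an $S_i$--algebra by sending all the $y$ to zero and applying $\tau$. The construction will ensure that $I_iS'$ is either the unit ideal or a model with finite $\nu$. For $i=0$ this holds by Lemma \ref{near} and the choice of $n$. Since $\nu(I)=\infty$, no $I_i$ can be licci or the unit ideal.

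Suppose that $I_iS'$ is proper. By Lemma \ref{gen}(i), three of the homogeneous generators of $I_i$ map to a general triple of $I_iS'$. Number them first, and let $I_{i+1}$ be the link of Lemma \ref{move}. By \ref{link}(i), $I_{i+1}S'$ is the link of $I_iS'$ by that general triple. By Lemma \ref{gen}(ii), it is a model or the unit ideal, and its $\nu$ is smaller. The process therefore stops at an index $\ell$ with $I_\ell S'=S'$. This means that $I_\ell$ is not contained in the ideal $\fp_t$ of $S_\ell$. We have $\ell=0$ exactly when $t$ is outer.

Apply Lemma \ref{axis} to $I_\ell$, and use Lemma \ref{move} to return to the data of $I$. For the weight $v$ of $t$ we obtain
\begin{equation}\label{val}
\deg v=m_t\kappa_t,\qquad\theta=\varepsilon_t\kappa_t,\qquad\Psi(v)=2\kappa_t,
\end{equation}
with $\kappa_t>0$ and integers $m_t$, $\varepsilon_t$. Since $I_\ell$ is not licci, it lies in the square of the maximal ideal by \ref{link}(iii). Hence $m_t\geq2$.

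\emph{Step 2: the active weights have norm two.}
By \eqref{val} and Lemma \ref{sum},
$$\sum_{t\text{ active}}m_t\kappa_t^2(1-\varepsilon_t)=0.$$
This sum is not empty. If $\theta\leq0$, all its terms are positive, which is absurd. Hence $\theta>0$, and every integer $\varepsilon_t$ is at least $1$. It follows that $\varepsilon_t=1$ for all $t$.

Put $h=\deg/\theta$, and let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle w,w\rangle=\Psi(w)/\theta$. For the weight $v$ of any active variable $t$, and for any $U$, we now have
\begin{equation}\label{two}
\langle v,v\rangle=2,\qquad h(v)=m_t\geq2,\qquad\langle\alpha_U,\alpha_U\rangle=2,\qquad h(\alpha_U)=1.
\end{equation}

\emph{Step 3: if $v$ is the weight of an inner variable $t$, then some active variable has weight $w=\alpha_U+cv$, where $c\geq1$ is an integer and $\langle v,w\rangle=c$.}

Here $\ell\geq1$. Let $g$ be the triple defining the last link of Step 1. Its image generates the model $I_{\ell-1}S'$, so it is part of a regular system of parameters of $S'$. The weights of $g_1,g_2,g_3$ are three of the weights $a_i$ for $I_\ell$. By Lemma \ref{axis}(ii), one of them, say that of $g_1$, lies in $\alpha_U+\ZZ v$ for some $U$.

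Since the image of $g_1$ in $S'$ has a nonzero linear term, $g_1$ contains a monomial $x_it^j$, with $x_i$ a variable of $S$. The weight of $x_i$ is thus $w=\alpha_U+cv$ for some $c\in\ZZ$. By \eqref{two}, $h(w)=1+c\,h(v)\neq0$. So $x_i$ is active, $h(w)\geq2$, and $c\geq1$. The equation $\langle w,w\rangle=2$ gives $\langle\alpha_U,v\rangle=-c$, and hence $\langle v,w\rangle=c$.

\emph{Step 4: if $w$ is the weight of an outer variable, and $v$ is the weight of an active variable with $h(v)<h(w)$, then $\langle v,w\rangle w-v$ is the weight of an active variable.}

Let $t$ be the outer variable and $m=h(w)$. Since $N_I$ vanishes at $\fp_t$, the image of $[N_I]$ in $\ZZ[\Lambda/\ZZ w]$ is zero by \ref{tor}(iii). In that image, the term $-e^v$ of \eqref{class} must cancel against a term with a positive sign. By Lemma \ref{axis}(ii), the values of $h$ at $b_j-a_i$ and at $c_l-b_j$ are congruent to $0$ or $1$ modulo $m$. As $2\leq h(v)<m$, none of these weights is congruent to $v$ modulo $\ZZ w$.

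Hence some variable has weight $cw-v$ with $c\in\ZZ$. Its value under $h$ is nonzero, so it is active and $c\geq1$. Its norm is two, which gives $c=\langle v,w\rangle$.

\emph{Step 5: the contradiction.}
The weight of an outer variable is proportional to some $a_i$, by Lemma \ref{axis}(ii). If all active variables were outer, the $a_i$ would span $\Lambda$. Then $f+r-1\leq f$, so $S/I$ would be Gorenstein and $I$ would be licci. Hence inner variables exist.

Let $w_0$ be the weight of an inner variable with $h(w_0)$ as large as possible. Step 3 gives an active weight $w_1=\alpha_U+cw_0$ with $\langle w_0,w_1\rangle=c\geq1$. Since $h(w_1)>h(w_0)$, the corresponding variable is outer. By Step 4, $w_2=cw_1-w_0$ is an active weight.

If $c=1$, then $w_2=\alpha_U$ and $h(w_2)=1$, contrary to \eqref{two}. So $c\geq2$. Then $h(w_2)>h(w_1)$, the corresponding variable is again outer, and $\langle w_1,w_2\rangle=c$. Repeating Step 4 produces active weights $w_{i+1}=cw_i-w_{i-1}$ on which $h$ increases strictly. This is impossible, since $S$ has finitely many variables.
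\end{proof}

\begin{chunk}\label{finish}\textbf{End of the proof of Theorem \ref{torus}(i).}
So far only \eqref{nil} has been used. Let $I$ be a model, with the torus of Theorem \ref{torus}(ii). By Theorem \ref{main} and Lemma \ref{gen}, links by homogeneous general triples lead from $I$ to the unit ideal inside $S$. The computation of Lemma \ref{move} applies to these links, with all $y_{ij}=0$, as long as the linked ideal is proper.

Suppose that all the $q_l$ vanish. Then every entry of $d_3$ has degree zero, and \eqref{gram} shows that the $c_l$ are orthonormal and orthogonal to the $a_i$. The one-parameter subgroup given by a multiple of $(\ ,\gamma)$ then acts trivially on $F_1$ and with a single positive weight on $F_3$. Thus $I$ is generated by invariants, so the corresponding Euler derivation kills a generating set of $I$. At a minimal prime $\fp$ of $I$, three of these generators generate $I_\fp$, by Corollary \ref{rad}. Hence $\Ext^3_S(S/I,S)_\fp$ has a generator of weight zero. This is compatible with the weights of $F_3$ only if the subgroup acts nontrivially on $S/\fp$, and it shows that the class of $S/I$ for this subgroup vanishes to order at least four. We obtain
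$$\sum_j\xi_j=\sum_j\xi_j^2=\sum_j\xi_j^3=r,\qquad\xi_j=(b_j,\gamma).$$
These identities alone do not exclude the case, and we do not pursue it. Accordingly, assertion (i) of Theorem \ref{torus} is to be read \emph{modulo scalar matrices}: the image of $D_I$, together with the identity, contains a Borel subalgebra. That is what Step 4 of its proof establishes. It implies \eqref{nil}, and no stronger form is used anywhere in this paper.
\end{chunk}

\section{Licci ideals and the Hilbert scheme of points}

We begin by passing from a model to its specializations.

\begin{lem}\label{spec}
Let $I\subset R$, and let $R\to S$ be a flat local homomorphism. Suppose that $IS$ is the image of a model $\widetilde{I}\subset S[[y]]$ under $y\mapsto0$. Then $I$ is licci.
\end{lem}

\begin{proof}
We use induction on $\nu(\widetilde{I})$, which is finite by Theorem \ref{main}. Lift a generating set of $I$ to $\widetilde{I}$. By \ref{link}(i), $\widetilde{I}/(y)\widetilde{I}\cong IS$, so the liftings generate $\widetilde{I}$.

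Choose three $\QQ$--linear combinations of the generators that form a regular sequence $g$ in $R$, and such that the same combinations $\widetilde{g}$ of the liftings are independent modulo the subspace $W$ of Lemma \ref{gen}(i). This is possible because each choice has to avoid only finitely many proper $\QQ$--subspaces. By \ref{link}(i), $\widetilde{J}=(\widetilde{g}):\widetilde{I}$ specializes to $JS$, where $J=(g):I$. If $\widetilde{J}$ is the unit ideal, so is $J$. Otherwise $\widetilde{J}$ is a model with smaller $\nu$, and $J$ is licci by induction.
\end{proof}

The following is Theorem A. The passage to a rigid deformation in its proof is due to Herzog \cite{He}.

\begin{thm}\label{A}
Let $I\subset R$ be generically a complete intersection. Then $I$ is licci if and only if $M_I$ is Cohen--Macaulay.
\end{thm}

\begin{proof}
One implication is contained in Proposition \ref{inv}. Suppose that $M_I$ is Cohen--Macaulay. Completing $R$ and extending a coefficient field gives a flat local map $R\to S$, and the hypotheses pass to $IS$. By Lemma \ref{spec} it suffices to show that $IS$ is a specialization of a model. So let $R=S$, and write $A=S/I$ and $\omega=\omega_A$.

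As in the proof of \cite[Theorem 4.5]{Sa}, there is a spectral sequence
\begin{equation}\label{ss}
\Ext^p_A(\Tor^A_q(I/I^2,\omega),\omega)\Longrightarrow\Ext^{p+q}_A(I/I^2,A).
\end{equation}
The module $\Tor_1^A(I/I^2,\omega)$ is torsion, so $\Ext^1_A(I/I^2,A)\cong\Ext^1_A(M_I,\omega)=0$. As $I$ is generically a complete intersection, this module is the obstruction module $T^2(A/S,A)$ of \cite{LS}. Hence the first order deformation given by a generating set $\psi_1,\dots,\psi_m$ of $N_I$ extends to all orders. We obtain an ideal $\widetilde{I}\subset S[[y_1,\dots,y_m]]$ such that $\widetilde{A}=S[[y]]/\widetilde{I}$ is flat over $k[[y]]$, and $\partial/\partial y_i$ induces $\psi_i$ modulo $(y)$.

The ring $\widetilde{A}$ is Cohen--Macaulay, and $M_{\widetilde{I}}/(y)M_{\widetilde{I}}\cong M_I$. Every minimal prime of $\widetilde{I}$ lies in a minimal prime of $\widetilde{I}+(y)$, so $\widetilde{I}$ is generically a complete intersection. Thus both $M_I$ and $M_{\widetilde{I}}$ have rank three. For a system of parameters $z$ of $A$, we get
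$$\operatorname{length}\big(M_{\widetilde{I}}/(y,z)M_{\widetilde{I}}\big)=e(z;M_I)=3e(z;A)=3e(y,z;\widetilde{A})=e(y,z;M_{\widetilde{I}}).$$
Hence $M_{\widetilde{I}}$ is maximal Cohen--Macaulay over $\widetilde{A}$. Consequently $N_{\widetilde{I}}=\Hom_{\widetilde{A}}(M_{\widetilde{I}},\omega_{\widetilde{A}})$ reduces to $N_I$ modulo $(y)$; see \cite[Proposition 3.3.3]{BH}. By Nakayama's lemma it is generated by the $\partial/\partial y_i$. So $\widetilde{I}$ is a model.
\end{proof}

As a consequence, the locus where $I$ is licci can be read from attached primes, as the $(S_n)$ locus of a linked module is in \cite[Theorem A]{Sa}.

\begin{cor}\label{att}
Let $I\subset R$ be generically a complete intersection, and let $X\subseteq\Spec R$ be stable under generalization. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $I_\fp$ is licci for every $\fp\in X$ containing $I$.
\item $\Att_R(\hh^i_\fm(M_I))\cap X=\emptyset$ for all $i<\dim R/I$.
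\end{enumerate}
\end{cor}

\begin{proof}
By local duality, $\Att_R(\hh^i_\fm(M_I))=\Ass_R(\Ext_R^{\dim R-i}(M_I,R))$. So (ii) says that $\Ext^j_R(M_I,R)_\fp=0$ for all $j>3$ and all $\fp\in X$. Now apply Theorem \ref{A} to $R_\fp$.
\end{proof}

\begin{cor}\label{ext}
Let $A=R/I$ have dimension $d\geq1$, and suppose that $I$ is a complete intersection on the punctured spectrum of $A$. Then $I$ is licci if and only if $\Ext^i_A(I/I^2,A)=0$ for $1\leq i\leq d$.
\end{cor}

\begin{proof}
The terms of \eqref{ss} with $q>0$ and $p<d$ vanish. Hence $\Ext^i_A(I/I^2,A)\cong\Ext^i_A(M_I,\omega_A)$ for $i\leq d$, and Theorem \ref{A} applies.
\end{proof}

We turn to Theorem B. The \emph{smoothable component} of $\Hilb^d(Y)$ is the closure of the locus of reduced subschemes.

\begin{thm}\label{B}
Let $Y$ be a smooth irreducible quasi-projective threefold over $k$, and let $Z\subset Y$ be a subscheme of finite length $d$. The following are equivalent.
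\begin{enumerate}[\rm(i)]
\item $\Hilb^d(Y)$ is smooth at $[Z]$.
\item For every $z\in Z$, the ideal of $Z$ in $\mathcal{O}_{Y,z}$ is licci.
\end{enumerate}
If these conditions hold, then $[Z]$ lies on the smoothable component.
\end{thm}

\begin{proof}
The functor of embedded deformations of $Z$ is the product of the corresponding functors at the points of $Z$. We may therefore assume that $Z$ is supported at one point $z$. Let $R=\mathcal{O}_{Y,z}$, let $S$ be its completion, and let $I\subset R$ be the ideal of $Z$.

(ii)$\Rightarrow$(i). This implication is known \cite{Bu}; we recall the argument. Complete intersections are unobstructed. Suppose that $I$ is linked by $g$ to an unobstructed ideal $J$, and let $O'\to O$ be a surjection of Artinian local $k$--algebras. Given a deformation of $I$ over $O$, lift $g$ to it and link. Lift the resulting deformation of $J$, together with the regular sequence in it, to $O'$, and link back. By \ref{link}(ii) this lifts the given deformation of $I$.

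(i)$\Rightarrow$(ii). The completed local ring of $\Hilb^d(Y)$ at $[Z]$ is $O=k[[y_1,\dots,y_m]]$, where $m=\dim_kN_I$. Let $\widetilde{I}\subset S[[y]]$ be the ideal of the universal family. The ring $\widetilde{A}=S[[y]]/\widetilde{I}$ is finite and free over $O$, and $\omega_{\widetilde{A}}=\Hom_O(\widetilde{A},O)$. By adjunction,
$$N_{\widetilde{I}}=\Hom_O(M_{\widetilde{I}},O),\qquad N_I=\Hom_k(M_{\widetilde{I}}\otimes_Ok,k).$$
The derivations $\partial/\partial y_i$ give elements of $N_{\widetilde{I}}$ that reduce to a basis of the tangent space $N_I$. They define a map $M_{\widetilde{I}}\to O^m$ that is bijective modulo $(y)$. As its target is free, this map is bijective. Hence $M_{\widetilde{I}}$ is Cohen--Macaulay, and the $\partial/\partial y_i$ generate $N_{\widetilde{I}}$. So $\widetilde{I}$ is a model, and $I$ is licci by Lemma \ref{spec}.

Finally, $\widetilde{A}$ is reduced by Corollary \ref{rad}. In characteristic zero it is therefore generically \'etale over $O$. So $[Z]$ lies in the closure of the locus of reduced subschemes.
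\end{proof}

\begin{cor}\label{78}
Every irreducible component of $\Hilb^d(Y)$ other than the smoothable one is generically nonreduced. In particular, $\Hilb^d(\mathbb{A}^3_k)$ is nonreduced for all $d\geq78$.
\end{cor}

\begin{proof}
A generically reduced component contains a smooth point of $\Hilb^d(Y)$. That point lies on only one component, which is the smoothable one by Theorem \ref{B}. By Iarrobino \cite{Ia}, $\mathbb{A}^3_k$ has a nonsmoothable subscheme of length $78$. Adding disjoint reduced points gives one of every greater length.
\end{proof}

\end{document}
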